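\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\title{Ricci-flat metrics of generic holonomy on Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\geq 9$, we construct complete Ricci-flat metrics on $\R^N$ with Euclidean volume growth and holonomy $\mathrm{SO}(N)$. Their tangent cone at infinity is the cone over an iterated sine-cone. It splits off $\R^{N-8}$, although the metrics are irreducible.
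\end{abstract}

\section{Introduction and main results}
A complete Ricci-flat manifold $(M^N,g)$ has \emph{Euclidean volume growth} if balls of radius $T$ have volume at least $cT^N$ for some $c>0$. Its blow-down limits are then metric cones \cite{CC96}, called tangent cones at infinity. We are concerned with two questions:
\begin{itemize}
\item For which $N$ does $\R^N$ itself carry an irreducible metric of this kind?
\item Can a tangent cone at infinity split off a line if $g$ has the generic holonomy group $\mathrm{SO}(N)$?
\end{itemize}
On $\R^4$, every such metric is flat, as a consequence of \cite{CN15}. In even dimensions $N\geq6$, Li \cite{Li19}, Conlon--Rochon \cite{CR21} and Sz\'ekelyhidi \cite{Sze19} found non-flat Calabi--Yau examples whose tangent cones split off a factor $\mathbb{C}$. Their constructions rest on the complex Monge--Amp\`ere equation. Earlier examples with singular cross-section at infinity, such as the quasi-ALE spaces of Joyce \cite{Joy01}, also have special holonomy. Without special holonomy, there are metrics of cohomogeneity one \cite{Boh99,Win23,Chi21}, among them metrics on $\R^{4m+4}$. Their tangent cones have smooth cross-sections and do not split.

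As far as we know, the first question was open for every odd $N\geq5$, and the second one was open on every manifold. In this paper, we answer both affirmatively in all dimensions $N\geq9$.

\subsection{Existence}
\begin{thm}\label{main1}
For every $N\geq9$, there are infinitely many pairwise non-homothetic complete Ricci-flat metrics on $\R^N$ with Euclidean volume growth and holonomy group $\mathrm{SO}(N)$.
\end{thm}

The key idea comes from Kr\"oncke's work on sine-cones \cite{Kro21}. The cone over the sine-cone of an Einstein manifold $Y$ is the product $\R\times C(Y)$. Kr\"oncke uses this to extend a harmonic tensor $r^\mu H$ on $C(Y)$ to homogeneous harmonic tensors
\begin{equation}\label{list}
(z^j+c_1z^{j-2}r^2+\dots)\,r^{\mu}H,\qquad j=0,1,2,\dots
\end{equation}
on the product, and he shows that these account for the corresponding part of the spectrum of the sine-cone. We use them for a nonlinear problem.

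Suppose that a Ricci-flat manifold $B$ approaches $C(Y)$ with leading term $r^\mu H$, $\mu<0$. Rescaling $B$ by a factor $\ep$ multiplies this term by $\ep^{|\mu|}$. Thus \eqref{list} describes a family of copies of $B$ whose scale satisfies $\ep(z)^{|\mu|}=A(z)$, where $A$ is a polynomial. We need $A$ to be positive and non-constant, and we need $\ep$ to grow sublinearly. A quadratic polynomial does this if $|\mu|>2$.

There is such a metric $g_B$ on $B=\R^8$. It is asymptotic to the cone $C=C(Y)$ over Jensen's squashed sphere $Y=S^7$, with $\mu=-\frac83$. The list \eqref{list} enters a second time when we invert the linearized operator, since it tells us which growth rates have to be avoided.

\subsection{Asymptotic geometry}
Theorem \ref{main1} follows from a more precise statement.
\begin{thm}\label{main2}
Let $k\geq1$ and let $Q$ be a positive definite quadratic form on $\R^k$. For all sufficiently small $\delta>0$, there is a smooth Ricci-flat metric $g=g_{Q,\delta}$ on $\R^k\times\R^8$ with the following properties.
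\begin{itemize}
\item[(i)] $g$ is uniformly equivalent to the Euclidean metric. Its unique tangent cone at infinity is $\R^k\times C$, the cone over the $k$-fold sine-cone of $Y$.
\item[(ii)] The curvature is $O(\mathrm{dist}^{-3/2})$ at infinity, and this exponent is optimal.
\item[(iii)] The holonomy group of $g$ is $\mathrm{SO}(k+8)$.
\item[(iv)] If $g_{Q,\delta}$ and $g_{Q',\delta'}$ are homothetic, then $Q$ and $Q'$ agree up to scaling and the action of $\mathrm{O}(k)$. For fixed $Q$, the metrics $g_{Q,\delta}$ fall into infinitely many homothety classes.
\end{itemize}
\end{thm}

\begin{rem}
The metric $g_B$ is known, see \cite{Chi21} and the related analysis in \cite{Boh99,Win23}. We construct it again because we need a monotonicity property and its exact leading term. Prescribing a solution by a Jacobi field on a cylindrical cone is an idea from the theory of minimal hypersurfaces \cite{Sim89,Sze21}. Our patching of model inverses follows the scheme used for the scalar Laplacian in \cite{Sze19}. The method does not reach $\R^5$ and $\R^7$.
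\end{rem}

\section{The fibre and its tangent cone}
We use the conventions $\Delta=\nabla^*\nabla$ and $\Delta_E=\nabla^*\nabla-2\mathring R$. On a Ricci-flat manifold, $\Delta_E$ is the Lichnerowicz Laplacian $\Delta_L$. It commutes with the trace, the divergence and the Hessian. On transverse traceless (TT) tensors, it is twice the linearized Ricci tensor \cite{Bes}. We write $\lesssim$ and $\asymp$ for estimates whose constants do not depend on the point or on $\delta$.

The group $\mathrm{Sp}(2)\mathrm{Sp}(1)$ acts on $\R^8=\mathbb{H}^2$, and \emph{invariant} always refers to this action. Let $g_{\mathcal V}+g_{\mathcal H}$ be the splitting of the unit round metric along the Hopf fibration $S^3\to S^7\to S^4$. The vertical and horizontal spaces are inequivalent, irreducible and nontrivial isotropy modules. We consider metrics
\begin{equation}\label{ansatz}
ds^2+a(s)^2g_{\mathcal V}+b(s)^2g_{\mathcal H},\qquad a=Re^{4y/7},\quad b=Re^{-3y/7}.
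\end{equation}
Jensen's metric $g_Y$ is the Einstein metric on $S^7$ with $b^2=5a^2$, scaled such that $\ric=6g_Y$. We regard $g_C=dr^2+r^2g_Y$ as a metric on $\R^8\setminus\{0\}$, where $r=|x|$.

\begin{prop}\label{fibre}
There is a smooth Ricci-flat metric $g_B$ of the form \eqref{ansatz} on $B=\R^8$ with the following properties.
\begin{itemize}
\item[(i)] $y'<0$ for $s>0$. Moreover, $|y'|\asymp s$ near $0$ and $|y'|\asymp s^{-11/3}$ near infinity.
\item[(ii)] After a radial change of coordinates,
\[
g_B=g_C+r^{-8/3}H+O(r^{-10/3})\qquad (r\geq1),
\]
where each derivative of the remainder gains a factor $r^{-1}$. Here $H=r^2H_Y$, and $H_Y\neq0$ is an invariant TT-tensor on $Y$ with $\Delta_EH_Y=-\frac{80}9H_Y$.
\end{itemize}
\end{prop}
\begin{proof}
Put $t=\log R$ and $p=dy/dt$. By Lemma \ref{odelemma}, we have to solve
\begin{equation}\label{ode}
\frac{dy}{dt}=p,\qquad \frac{dp}{dt}=-\Big(1-\frac2{49}p^2\Big)(6p+\Phi(y)),
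\end{equation}
where
\[
\Phi=\frac{14(\tau-1)(5-\tau)}{\tau^2+8\tau-2},\qquad \tau=e^{-2y},
\]
and then recover $s$ from \eqref{constraint}. The system has rest points at $y=0$ and at $y=y_J:=-\frac12\log5$. We have $\Phi'(0)=-16$ and $\Phi'(y_J)=\frac{80}9$. Hence the first point is a saddle with eigenvalues $2$ and $-8$, and the second is a node with eigenvalues $-\frac83$ and $-\frac{10}3$.

Take the unstable branch of the saddle on which $y<0$. Along it, $y$ is an analytic function of $e^{2t}=R^2$ with $y\asymp-R^2$. By \eqref{constraint}, $R$ is an odd analytic function of $s$ with $R'(0)=1$. Thus $b/s$ and $(a^2-b^2)/s^4$ are even analytic functions, and $b'(0)=1$. Since $s^4g_{\mathcal V}$ is a polynomial tensor on $\R^8$, the metric is smooth at the origin.

By Lemma \ref{barrier}, the trajectory satisfies $0<-p<3(y-y_J)$ and converges to the node. Therefore
\[
y-y_J=\gamma_0e^{-8t/3}+O(e^{-10t/3}),
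\]
with a corresponding expansion for $p$. The bound on $p$ gives $y-y_J\gtrsim e^{-3t}$, so $\gamma_0>0$. The function $W$ in \eqref{constraint} has a critical point at $y_J$, so $R'=c+O(R^{-16/3})$ for some $c>0$. Consequently, $R=cr(1+O(r^{-16/3}))$ with $r=s+s_0$ for a suitable $s_0$. We use this $r$ as radial coordinate for large $s$. This proves (i) and the expansion in (ii). The derivative bounds follow from the differential equations.

The tensor $H_Y$ is a multiple of $4g_Y|_{\mathcal V}-3g_Y|_{\mathcal H}$. It spans the invariant traceless tensors, and it is divergence-free because $Y$ has no invariant $1$-forms. Thus $\Delta_EH_Y=\kappa H_Y$ for some $\kappa$. On the cone, we have
\begin{equation}\label{coneTT}
\Delta_E(\varphi H)=(-\varphi''-7r^{-1}\varphi'+\kappa r^{-2}\varphi)H,
\end{equation}
see \cite[Appendix A]{Kro21}. The leading term $r^{-8/3}H$ solves the linearized equation, which forces $\kappa=-\frac{80}9$.
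\end{proof}

\begin{lem}\label{kernel}
Let $h$ be an invariant symmetric $2$-tensor on $B$ with $|h|+|\nabla h|=O(r^{-3})$ and $\Delta_Eh=-\lambda h$, $\lambda\geq0$. Then $h=0$. In particular, $\Delta_E\geq0$ on invariant tensors.
\end{lem}
\begin{proof}
The trace and the divergence of $h$ decay and are annihilated by $\Delta+\lambda$. They vanish by the maximum principle. Let $h_0,h_1,h_2$ be the eigenvalues of $h$ in the radial, vertical and horizontal directions. By Lemma \ref{ttlemma},
\begin{equation}\label{div}
(R^8h_0)'=\tfrac{12}7R^8y'(h_1-h_2).
\end{equation}
Hence $h_0=O(s^2)$ near $0$, and $h_0=O(s^{-17/3})$ near infinity.

Let $f$ be the smooth radial function with $f'=8R^{-7}\int_0^sR^7$, so that $\Delta f=-8$. Then $h^*=\nabla^2f-g_B$ is a TT-tensor with $\Delta_Eh^*=0$, and $h^*_1-h^*_2=y'f'$. Applying \eqref{div} to $h^*$, we get $h_0^*>0$ for $s>0$. We also get $h_0^*\asymp s^4$ near $0$ and $h_0^*\asymp s^{-16/3}$ near infinity.

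By \eqref{h0}, the quotient $\psi=h_0/h_0^*$ satisfies
\[
(m\psi')'=\lambda m\psi,\qquad m=R^7(h_0^*)^2/(y')^2 .
\]
Therefore $(m\psi\psi')'\geq0$. Near $0$, we have $m\asymp s^{13}$, $\psi=O(s^{-2})$ and $\psi'=O(s^{-3})$, so $m\psi\psi'\to0$. It follows that $\psi^2$ is nondecreasing. Since $\psi=O(s^{-1/3})$ at infinity, $\psi$ vanishes. Now \eqref{div} gives $h_1=h_2$, and so $h=0$.

The curvature of $B$ tends to zero, so the essential spectrum of $\Delta_E$ is nonnegative. A negative eigenvalue would have an exponentially decaying eigentensor, which we have just excluded.
\end{proof}

\section{The Einstein operator on two model spaces}
From now on, $z\in\R^k$ and $x\in\R^8$. A tensor is called \emph{even} if it is invariant under $z\mapsto-z$. Fix $\gamma\in(0,1)$. Given a scale function $\ell$ and a weight $w$, we define
\[
\|h\|_{C^{j,\gamma}_w}=\sup_P\,w(P)^{-1}\,\|h(P+\ell(P)\,\cdot\,)\|_{C^{j,\gamma}(B_{1/10})},
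\]
using the components of $h$ in Euclidean coordinates. In these rescaled balls, all metrics below are uniformly elliptic and have bounded derivatives. Hence the Schauder estimates hold with uniform constants.

\subsection{The product cone}
Let $g_0=|dz|^2+g_C$, and use the scale $\ell=r$. Every invariant symmetric $2$-tensor is a combination, with coefficients depending on $(z,r)$, of the tensors $e$ in the following table.
\[
\begin{array}{c|cccc}
e& dz_i\odot dz_j,\ g_C& dz_i\odot dr& 8dr^2-g_C& H\\ \hline
\nu& 0&7&16&-80/9\\
\mu&0&1&2&-8/3
\end{array}
\]
Each $e$ is parallel in the $z$- and $r$-directions and satisfies $\Delta_Ee=\nu r^{-2}e$. For $H$, this is \eqref{coneTT}. For the others, it follows from $\nabla dr=rg_Y$ and $\mathring Re=0$. In each case $\mu(\mu+6)=\nu$, so that
\begin{equation}\label{separation}
\Delta_E(r^\mu\psi\,e)=r^\mu(D_d\psi)\,e,\qquad
D_d=-\sum_i\partial_{z_i}^2-\partial_r^2-\frac{d-1}r\partial_r,\quad d=8+2\mu .
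\end{equation}
Homogeneous polynomials in $z$ and $r^2$ in the kernel of $D_d$ give the harmonic tensors \eqref{list}. We use the members with $j=0$ and $j=2$. With $c_Q=\frac38\tr Q$, the tensor
\begin{equation}\label{u}
u=\big(1+\delta^2Q(z)-c_Q\delta^2r^2\big)\,r^{-8/3}H
\end{equation}
is TT and satisfies $\Delta_Eu=0$. So it solves the linearized Ricci-flat equation on $\R^k\times C$.

We will invert $\Delta_E$ on tensors of degree $-\frac56$ at infinity. For $e=H$, the degrees in \eqref{list} are $-\frac83,-\frac53,-\frac23,\dots$. The first has to be subtracted from the Green's function, the second is excluded by parity, and the others exceed $-\frac56$.

\begin{prop}\label{cone}
Let $\rho=(1+|z|^2+r^2)^{1/2}$. On even invariant tensors, the operator
\[
\Delta_E:C^{2,\gamma}_{r^{-3}\rho^{13/6}}\to C^{0,\gamma}_{r^{-5}\rho^{13/6}}
\]
of $\R^k\times C$ has a bounded right inverse.
\end{prop}
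\begin{proof}
Put $\alpha=3+\mu$, so that $d-2=2\alpha>0$. By \eqref{separation} and the Schauder estimates, it suffices to solve $D_d\psi=F$ linearly, with $|\psi|\lesssim r^{-\alpha}\rho^{13/6}$ whenever $|F|\leq r^{-\alpha-2}\rho^{13/6}$.

Write $P=(z,r)$ and $dm=r^{d-1}dr\,dz$. For real $d>2$, the fundamental solution of $D_d$ with respect to $dm$ is \cite{Wei48,DW54}
\[
\Gamma(P,P')=c_{k,d}\int_0^\pi\big(|z-z'|^2+r^2+r'^2-2rr'\cos\phi\big)^{1-\frac{k+d}2}\sin^{d-2}\phi\,d\phi .
\]
Since $r^2+r'^2-2rr'\cos\phi\geq\max(r,r')^2\sin^2\phi$, we have $\int\Gamma\,dz'\lesssim\max(r,r')^{2-d}$. Because $0<\alpha<d-2$, this yields
\begin{equation}\label{near}
\int_{|P'|\leq4\rho(P)}\Gamma\,|F|\,dm\lesssim\rho^{13/6}\int_0^\infty\max(r,r')^{2-d}\,r'^{\,d-3-\alpha}dr'\lesssim\rho^{13/6}r^{-\alpha}.
\end{equation}
Moreover, for $T\geq1$,
\begin{equation}\label{shell}
\int_{T\leq|P'|\leq2T}|P'|^{2-k-d}\,|F|\,dm\lesssim T^{13/6-\alpha}.
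\end{equation}

If $\mu\geq0$, we set $\psi=\int\Gamma F\,dm$. For $|P'|\geq4\rho(P)$, we have $\Gamma\lesssim|P'|^{2-k-d}$. As $\alpha\geq3$, summing \eqref{shell} over dyadic shells bounds this part of the integral by $\rho^{13/6-\alpha}\leq\rho^{13/6}r^{-\alpha}$.

If $\mu=-\frac83$, then $\alpha=\frac13$ and $F$ is even in $z$. Let $\Gamma^+$ be the average of $\Gamma$ over $z\mapsto\pm z$, and set
\[
\psi(P)=\int\big(\Gamma^+(P,P')-\mathbf 1_{\{|P'|\geq1\}}\Gamma(0,P')\big)F(P')\,dm(P').
\]
By \eqref{near} and \eqref{shell}, the region $|P'|\leq4\rho(P)$ contributes $O(\rho^{13/6}r^{-1/3})$. In the remaining region, we expand the kernel in $P$. The linear terms cancel under $z\mapsto-z$ and $\phi\mapsto\pi-\phi$, so the kernel is $O(|P|^2|P'|^{-k-d})$. By \eqref{shell}, this region contributes at most a multiple of
\[
\rho^2\sum_{T=2^i\geq\rho}T^{-1/6}\lesssim\rho^{11/6}\leq\rho^{13/6}r^{-1/3}.
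\]
The subtracted term is constant in $P$, so $D_d\psi=F$.
\end{proof}

\subsection{The product with the fibre}
On $\R^k\times B$, we use the scale $\ell=(1+r^2)^{1/2}$.
\begin{prop}\label{cylinder}
On invariant tensors on $\R^k\times B$, the operator $\Delta_E:C^{2,\gamma}_{\ell^{-3}}\to C^{0,\gamma}_{\ell^{-5}}$ is an isomorphism.
\end{prop}
\begin{proof}
We have $\Delta_E=-\sum\partial_{z_i}^2+L_B$. Here $L_B$ is a direct sum of copies of the Laplacians of $B$ on functions and $1$-forms and of the Einstein operator of $B$. By Lemma \ref{kernel} and the maximum principle, $L_B$ is nonnegative on invariant sections and has no invariant kernel of size $O(\ell^{-3})$.

\emph{Injectivity.} Suppose that $\Delta_Eh=0$ and $|h|\lesssim\ell^{-3}$. Let $h'=\partial_{z_i}\partial_{z_j}h$. Then $\Delta_Eh'=0$, and interior estimates give $|\nabla^lh'|\lesssim\ell^{-5-l}$. Thus $M(z)=\int_B|h'(z,\cdot)|^2$ is bounded, and
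\[
\sum_i\partial_{z_i}^2M\geq2\int_B\langle L_Bh',h'\rangle\geq0 .
\]
Translate $h'$ along a maximizing sequence for $M$ and pass to a limit. By dominated convergence, the new function $M$ attains the original supremum at $z=0$. At this point $\int_B\langle L_Bh',h'\rangle=0$. Hence $L_Bh'=0$ and $h'=0$ there, so the supremum is zero. It follows that $h$ is affine in $z$. Being bounded, it does not depend on $z$. So $L_Bh=0$, and $h=0$.

\emph{Surjectivity.} Let $f$ be compactly supported. The Dirichlet spectrum of $L_B$ on invariant sections over $\{r\leq T\}$ is strictly positive, because a zero mode would extend to an element of the kernel on $B$. So we can solve $\Delta_Eh=f$ on $\R^k\times\{r\leq T\}$ with zero boundary values, and $h\to0$ as $|z|\to\infty$.

Express $h$ in an orthonormal basis of invariant tensors which are parallel in the $z$- and $s$-directions. On the coefficient vector, $\Delta_E$ acts as the scalar Laplacian plus a matrix $V(r)$. The matrix $r^2V$ converges to the diagonal matrix of the numbers $\nu$ in the table. Wherever $h\neq0$, we get
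\[
\Delta|h|\leq|f|+\big(\tfrac{80}9+o(1)\big)r^{-2}|h|,\qquad\text{while}\qquad\Delta r^{-3}=(9+o(1))r^{-5}
\]
as $r\to\infty$. Since $9>\frac{80}9$, the maximum principle for $r^3|h|$ gives a radius $r_0$ such that
\begin{equation}\label{apriori}
\sup\ell^3|h|\lesssim\sup\ell^5|f|+\sup_{r\leq r_0}|h|,
\end{equation}
uniformly in $T$.

For large $T$, the last term can be omitted. Otherwise, we find $T_i\to\infty$ and solutions with $\sup_{r\leq r_0}|h_i|=1$ and $\sup\ell^5|f_i|\to0$. After translations in $z$, a subsequence converges locally in $C^1$ to a nonzero solution of $\Delta_Eh=0$. It is $O(\ell^{-3})$ by \eqref{apriori}, which contradicts injectivity.

We now let $T\to\infty$, approximate a general $f$ by cutting it off, and apply the Schauder estimates.
\end{proof}

\section{Construction of the metrics}
\subsection{The approximate solution}
We put
\[
A=1+\delta^2Q(z),\qquad\ep=A^{3/8},\qquad L=\delta^{-1}A^{1/2},
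\]
and we use the functions
\[
\ell=(\ep^2+r^2)^{1/2},\qquad\rho=(L^2+r^2)^{1/2},\qquad\theta=\delta^{3/4}\rho^{-1/4}\leq\delta .
\]
Here $\ep$ is the size of the fibre, and $L\asymp\delta^{-1}+|z|$ is the length over which it varies: $|\partial_z^j\log\ep|\lesssim L^{-j}$ for $j\geq1$. We have $\ep/L\leq\delta$. On $\{r\leq2L\}$, we have $\rho\asymp L$ and $\theta\asymp\ep/L$. Everywhere, $\theta\rho\lesssim\ell\lesssim\rho$. In this section, $\ell$ is the scale function, and every $O(\cdot)$ includes the corresponding bounds on derivatives at scale $\ell$.

Let $g_\ep$ be the metric on $\R^8$ with components $g_B(x/\ep)$. It is isometric to $\ep^2g_B$. By Proposition \ref{fibre},
\begin{equation}\label{geps}
g_\ep=g_C+Ar^{-8/3}H+E,\qquad \partial_z^jE=O\big(L^{-j}(\ep/r)^{10/3}\big)\quad\text{for }\ep\leq r\leq2L .
\end{equation}
Let $\chi$ be a cutoff function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We define
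\begin{align*}
v&=-c_Q\delta^2\,(1-\chi(r/\ep))\,r^{-2/3}H,\\
G&=|dz|^2+\chi(r/L)\,g_\ep+(1-\chi(r/L))\,(g_C+Ar^{-8/3}H)+v .
\end{align*}
Since $\delta^2=\ep^{8/3}L^{-2}$, we have $v=O((\ell/L)^2(\ep/\ell)^{8/3})$ for $r\leq2L$. For small $\delta$, $G$ is a smooth even invariant metric, uniformly equivalent to the Euclidean one. Near a point $(z_0,x_0)$, it satisfies
\begin{equation}\label{frozen}
G=|dz|^2+g_{\ep(z_0)}+O(\theta)\quad\text{if }r\leq L,\qquad G=g_0+O(\theta^{8/3})\quad\text{if }r\geq L .
\end{equation}

\begin{lem}\label{error}
$\ric(G)=O\big(\rho^{-2}(\theta\rho/\ell)^{10/3}\big)$.
\end{lem}
\begin{proof}
For $r\geq L$, we have $G=g_0+u+\chi(r/L)E$ with $u$ as in \eqref{u}. The term $u=O(\theta^{8/3})$ solves the linearized equation, and $\chi(r/L) E=O(\theta^{10/3})$. Hence $\ric(G)=O(\rho^{-2}\theta^{10/3})$.

For $r\leq L$, we have $G=|dz|^2+\hat g$ with $\hat g=g_\ep+v$. We must show that $\ric(G)=O(L^{-2}(\ep/\ell)^{10/3})$, and we use the formulas of Lemma \ref{family}.

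First consider the mixed components. The tensor $\ep\,\partial_\ep g_\ep=2g_\ep-\mathcal L_{r\partial_r}g_\ep$ is the sum of a constant multiple of $g_\ep$ and a Hessian, because radial vector fields are gradients. As $g_\ep$ is Ricci-flat, this tensor is annihilated by $\dv-d\tr$. Thus only terms involving $v$ remain.

If $r\leq2\ep$, then $\partial_z^j\hat g=O(L^{-j})$ and $v=O(\ep^2/L^2)$. So all components of $\ric(G)$ are $O(L^{-2})$.

If $2\ep\leq r\leq L$, then $v$ does not depend on $z$, and $\partial_z\hat g=O(L^{-1}(\ep/r)^{8/3})$. The mixed components are therefore $O(rL^{-3}(\ep/r)^{16/3})$. The terms quadratic in $\partial_z\hat g$ are $O(L^{-2}(\ep/r)^{16/3})$. Since $H$ is traceless for $g_C$, \eqref{geps} gives $\tr\partial_z^2\hat g=O(L^{-2}(\ep/r)^{10/3})$. Finally,
\begin{align*}
\ric(\hat g)&=\tfrac12\Delta_E^Cv+O\big(L^{-2}(\ep/r)^{16/3}\big),\\
-\tfrac12\textstyle\sum_i\partial_{z_i}^2\hat g&=-\delta^2(\tr Q)\,r^{-8/3}H+O\big(L^{-2}(\ep/r)^{10/3}\big).
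\end{align*}
The two leading terms add up to $\frac12\Delta_Eu=0$.
\end{proof}

\subsection{Inverting the linearized operator}
We use the weight
\[
w=\theta^{10/3}(\rho/\ell)^3=\delta^{5/2}\rho^{13/6}\ell^{-3}.
\]
Let $\mathcal X$ and $\mathcal Y$ be the spaces of even invariant tensors in $C^{2,\gamma}_w$ and $C^{0,\gamma}_{\ell^{-2}w}$, respectively. From Lemma \ref{error} and $\theta\rho\lesssim\ell\lesssim\rho$, we obtain
\begin{equation}\label{small}
\|\ric(G)\|_{\mathcal Y}\lesssim1,\qquad w\lesssim\theta^{1/3}\leq\delta^{1/3}.
\end{equation}

\begin{prop}\label{inverse}
For small $\delta$, the Lichnerowicz Laplacian $\Delta_L:\mathcal X\to\mathcal Y$ of $G$ has a right inverse $S$ with $\|S\|\lesssim1$.
\end{prop}
\begin{proof}
Put $t=\log(\ell/\ep)/\log(L/\ep)$. On $\{t\leq1\}$, we have $\ell^j|\partial^jt|\lesssim|\log\delta|^{-1}$ for $j\geq1$. Choose three cutoff functions of $t$:
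\begin{itemize}
\item $\eta$ equals $1$ for $t\leq\frac38$ and $0$ for $t\geq\frac58$,
\item $\eta_{\rm out}$ equals $0$ for $t\leq\frac14$ and $1$ for $t\geq\frac38$,
\item $\eta_{\rm in}$ equals $1$ for $t\leq\frac58$ and $0$ for $t\geq\frac34$.
\end{itemize}

\emph{The outer region.} On $\{t\geq\frac14\}$, we have $\ell/\ep\geq\delta^{-1/4}$. Hence $\ell\asymp r$ and $G=g_0+O(\delta^{2/3})$. Since $\rho\asymp\delta^{-1}+|z|+r$, Proposition \ref{cone}, rescaled by $\delta^{-1}$, provides a right inverse $S_C$ on the cone. Its norm for the weight $r^{-3}\rho^{13/6}$ is bounded independently of $\delta$.

\emph{The inner region.} The function $\Lambda(z)=L(\ep/L)^{1/8}$ has Lipschitz constant $O(\delta^{1/8})$. So we can cover $\R^k$ by balls $U_i$ with centres $z^i$ and radii $\Lambda(z^i)$, such that the doubled balls $2U_i$ have bounded overlap. Choose a partition of unity $\psi_i$ subordinate to the $U_i$. Choose cutoff functions $\tilde\psi_i$ which equal $1$ on $U_i$ and are supported in $2U_i$. We may assume that the $j$-th derivatives of both are $O(\Lambda^{-j})$.

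On $\{z\in2U_i,\ t\leq\frac34\}$, we have $\ell\leq L(\ep/L)^{1/4}$. On this set, therefore,
\[
\ell/\Lambda\lesssim\delta^{1/8},\qquad\rho\asymp L(z^i),\qquad G=|dz|^2+g_{\ep(z^i)}+O(\delta^{1/8}).
\]
In particular, $w$ is comparable there to a constant times $(\ep(z^i)^2+r^2)^{-3/2}$. Let $S_i$ be the inverse from Proposition \ref{cylinder}, rescaled by $\ep(z^i)$.

\emph{Patching.} Define
\[
S_0f=\eta_{\rm out}\,S_C\big((1-\eta)f\big)+\sum_i\tilde\psi_i\,\eta_{\rm in}\,S_i(\psi_i\eta f),
\]
and average over $z\mapsto\pm z$. Then $\|S_0\|\lesssim1$. Each cutoff in front of an inverse equals $1$ on the support of the corresponding source. So $\Delta_LS_0f-f$ consists only of terms with derivatives of the cutoffs and of terms coming from the differences between $G$ and the model metrics. By the bounds above,
\[
\|\Delta_LS_0f-f\|_{\mathcal Y}\lesssim\big(|\log\delta|^{-1}+\delta^{1/8}\big)\|f\|_{\mathcal Y}.
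\]
For small $\delta$, we can take $S=S_0(\Delta_LS_0)^{-1}$.
\end{proof}

\subsection{Solving the nonlinear equation}
\begin{prop}\label{solution}
For small $\delta$, there is a smooth $h\in\mathcal X$ with $\|h\|_{\mathcal X}\lesssim1$ such that $g=G+h$ is Ricci-flat.
\end{prop}
\begin{proof}
Let $\beta_G=-\dv_G+\frac12d\tr_G$ be the Bianchi operator, and let $\nabla^{\rm sym}_g$ be the symmetrized covariant derivative. We first solve the gauged equation
\begin{equation}\label{gauged}
\ric(G+h)+\nabla^{\rm sym}_{G+h}(\beta_Gh)=0 .
\end{equation}
Its left-hand side is $\ric(G)+\frac12\Delta_Lh+\mathcal N(h)$, where $\mathcal N$ is at least quadratic in $h$, $\nabla h$ and $\nabla^2h$. By \eqref{small},
\[
\|\mathcal N(h)-\mathcal N(h')\|_{\mathcal Y}\lesssim\delta^{1/3}\big(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X}\big)\|h-h'\|_{\mathcal X}
\]
on any fixed ball in $\mathcal X$, once $\delta$ is small. Hence $f\mapsto-2\ric(G)-2\mathcal N(Sf)$ is a contraction of a ball in $\mathcal Y$ whose radius does not depend on $\delta$. If $f$ is its fixed point, then $h=Sf$ solves \eqref{gauged}. This equation is quasilinear and elliptic, so $h$ is smooth.

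It remains to show that $\omega=\beta_Gh$ vanishes. Applying $\beta_g$ to \eqref{gauged} gives $\Delta_g\omega=\ric_g(\omega)$. We have $|\omega|\lesssim\ell^{-1}w$, and \eqref{gauged} gives $|\ric_g|\lesssim\delta^{1/3}\ell^{-2}$.

Choose a positive radial function $\varphi_B$ on $B$ with $\Delta\varphi_B>0$ and $\varphi_B=r^{-1/2}$ for large $r$. To obtain it, prescribe the flux $-R^7\varphi_B'$ as a function with positive derivative for $s>0$. We take it to be a multiple of $s^8$ near $0$ and equal to the flux of $r^{-1/2}$ near infinity. Put $\varphi=\ep^{-1/2}\varphi_B(x/\ep)\asymp\ell^{-1/2}$. This function does not depend on $z$ where $r/\ep$ is large. By \eqref{frozen} and \eqref{small}, we have $\Delta_g\varphi\geq c\,\ell^{-2}\varphi$ for small $\delta$, with $c>0$ independent of $\delta$.

The quotient $|\omega|/\varphi\lesssim\theta^{1/3}$ tends to zero at infinity. At a positive maximum of this quotient, Kato's inequality would give
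\[
c\,\ell^{-2}\leq\frac{\Delta_g\varphi}\varphi\leq\frac{\Delta_g|\omega|}{|\omega|}\leq|\ric_g|\lesssim\delta^{1/3}\ell^{-2}.
\]
This is impossible for small $\delta$. Hence $\omega=0$ and $\ric_g=0$.
\end{proof}

\section{Holonomy and asymptotic geometry}
\begin{proof}[Proof of Theorem \ref{main2}]
Let $g=G+h$ be the metric of Proposition \ref{solution}.

(i) Since $h=O(\theta^{1/3})$, the metric $g$ is uniformly equivalent to the Euclidean one, and $g-G\to0$ at infinity. The blow-downs of $g$ by Euclidean dilations converge to $g_0$ in $C^2_{\rm loc}(\{r>0\})$.

The distance functions converge as well. For the upper bound, we move a given curve off $\{r=0\}$ by the map $x\mapsto x+\sigma x/r$, with $\sigma>0$ small. For the lower bound, we use the map $x\mapsto(1-\sigma/r)_+x$. It moves points by $O(\sigma)$. Because $G\geq|dz|^2$, it is $(1+o(1))$-Lipschitz from the blow-downs to $g_0$, outside a set whose diameter tends to zero. Letting $\sigma\to0$ shows that $\R^k\times C$ is the unique tangent cone. Its cross-section is the $k$-fold sine-cone of $Y$ by \cite{Kro21}.

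(ii) By \eqref{frozen} and \eqref{small},
\begin{equation}\label{curv}
|\Rm_g|=\ep^{-2}\big(|\Rm_B|(x/\ep)+O(\theta^{1/3})\big)\quad\text{if }r\leq L,\qquad|\Rm_g|\lesssim\rho^{-2}\quad\text{if }r\geq L .
\end{equation}
As $\ep^{-2}=(1+\delta^2Q(z))^{-3/4}$ and $B$ is not flat, the claim follows.

(iii) Suppose that $g$ is a Riemannian product of two factors of positive dimension. Both factors are contractible and hence noncompact. The curvature of $g$ tends to zero at infinity, so both are flat. This contradicts \eqref{curv}. By de Rham's theorem, $g$ is irreducible.

A locally symmetric Ricci-flat metric is flat, and $k+8\geq9$. So Berger's classification \cite[Chapter 10]{Bes} shows that either the holonomy group is $\mathrm{SO}(k+8)$ or $g$ is K\"ahler. In the second case, the complex structure would subconverge under blow-down to a parallel complex structure on $\R^k\times C$. But $C$ has holonomy $\mathrm{Spin}(7)$ \cite{Bar93,FKMS97}, which acts irreducibly on $\R^8$ and fixes no nonzero $2$-form. So there is no such complex structure.

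(iv) Let $c_B=\max|\Rm_B|$. For $z\neq0$, \eqref{curv} gives
\[
K(z):=\lim_{\sigma\to0}\,\lim_{\lambda\to\infty}\,\lambda^{3/2}\sup\big\{|\Rm_g|(P):|P-(\lambda z,0)|\leq\sigma\lambda\big\}=c_B\big(\delta^2Q(z)\big)^{-3/4}.
\]
Let $F$ be a homothety with $F^*g_{Q',\delta'}=c^2g_{Q,\delta}$. Its blow-downs subconverge to a homothety of $\R^k\times C$ which fixes the origin. This map preserves the singular set $\R^k\times\{0\}$ and acts on it as $cO$ for some $O\in\mathrm O(k)$. Hence $K'(cOz)=c^{-2}K(z)$, that is, $K'(Oz)=c^{-1/2}K(z)$. This proves the first assertion.

It also shows that $(\min_{|z|=1}K)^4/\sup|\Rm_g|$ is a homothety invariant. By \eqref{curv}, it is comparable to $\delta^{-6}$ for fixed $Q$. So it takes infinitely many values as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{main2} with $k=N-8$. Completeness and Euclidean volume growth follow from the uniform equivalence in part (i).
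\end{proof}

\appendix
\section{Some curvature formulas}
\begin{lem}\label{family}
Let $G=|dz|^2+\hat g_z$ on $\R^k\times X$, and write $\partial_i=\partial_{z_i}$. Then
\begin{align*}
\ric_G(\partial_i,\partial_j)&=-\tfrac12\tr\partial_i\partial_j\hat g+\tfrac14\langle\partial_i\hat g,\partial_j\hat g\rangle,\\
\ric_G(\partial_i,\cdot)|_{TX}&=\tfrac12(\dv-d\tr)\,\partial_i\hat g,\\
\ric_G|_{TX}&=\ric(\hat g)-\tfrac12\textstyle\sum_i\partial_i^2\hat g+\sum_i\partial_i\hat g*\partial_i\hat g .
\end{align*}
Here all contractions are taken with respect to $\hat g_z$.
\end{lem}
\begin{proof}
These are the Riccati, Codazzi and Gauss equations for the slices $\{z\}\times X$. Their second fundamental form in the parallel normal direction $\partial_i$ is $\frac12\partial_i\hat g$.
\end{proof}

\begin{lem}\label{odelemma}
Let $(y,p)$ solve \eqref{ode} with $1\leq\tau\leq5$ and $\frac2{49}p^2<1$. Put $R=e^t$ and define $s$ by
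\begin{equation}\label{constraint}
42\,(R')^2\big(1-\tfrac2{49}p^2\big)=W(y),\qquad W=6e^{6y/7}(\tau+8-2\tau^{-1}).
\end{equation}
Then the metric \eqref{ansatz} is Ricci-flat.
\end{lem}
\begin{proof}
The Ricci eigenvalues of $a^2g_{\mathcal V}+b^2g_{\mathcal H}$ are
\[
\ric_{\mathcal V}=2a^{-2}+4a^2b^{-4},\qquad\ric_{\mathcal H}=12b^{-2}-6a^2b^{-4},
\]
see \cite[Section 9.G]{Bes}. Hence the scalar curvature of this metric is $R^{-2}W$, and $\ric_{\mathcal V}-\ric_{\mathcal H}=-R^{-2}W\Phi/42$. Moreover, $dW/dy=\frac4{49}\Phi W$. With $t=\log R$, the Ricci-flat equations read
\[
t''+t'^2=-\tfrac{12}{49}y'^2,\qquad y''+7t'y'=-\frac{W\Phi}{42R^2},\qquad42t'^2-\tfrac{12}7y'^2=\frac W{R^2}.
\]
The third one is \eqref{constraint}. Its logarithmic derivative, combined with \eqref{ode}, gives the first. The second then follows by differentiating $y'=pt'$.
\end{proof}

\begin{lem}\label{ttlemma}
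An invariant TT-tensor $h$ on $B$ with eigenvalues $h_0,h_1,h_2$ satisfies \eqref{div} and
\begin{equation}\label{h0}
(\Delta_Eh)(\partial_s,\partial_s)=-h_0''-\Big(7\frac{R'}R-2\frac{y''}{y'}\Big)h_0'+b_0h_0,
\end{equation}
where the function $b_0(s)$ does not depend on $h$.
\end{lem}
\begin{proof}
Put $(d_1,d_2)=(3,4)$, and let $\lambda_1=R'/R+\frac47y'$ and $\lambda_2=R'/R-\frac37y'$ be the principal curvatures of the orbits. The TT-conditions are
\[
h_0+\textstyle\sum d_ih_i=0,\qquad h_0'+\sum d_i\lambda_i(h_0-h_i)=0,
\]
and together they give \eqref{div}. The radial sectional curvatures are $-\lambda_i'-\lambda_i^2$. Therefore
\[
(\Delta_Eh)(\partial_s,\partial_s)=-h_0''-7\frac{R'}Rh_0'+2\sum d_i\lambda_i^2h_0+2\sum d_i\lambda_i'h_i .
\]
We have $\sum d_i\lambda_i'h_i=-(R'/R)'h_0+\frac{12}7y''(h_1-h_2)$. Eliminating $h_1-h_2$ by means of \eqref{div} yields \eqref{h0}.
\end{proof}

\section{Verifying a barrier in the phase plane}
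\begin{lem}\label{barrier}
The unstable branch of \eqref{ode} at $(0,0)$ with $y<0$ satisfies $0<-p<3(y-y_J)$ and $\frac2{49}p^2<1$, and it converges to $(y_J,0)$.
\end{lem}
\begin{proof}
Put $q=-p$ and $\sigma=5-\tau\in[0,4]$. We use the barrier
\[
\zeta(y)=\tfrac3{10}\sigma=\tfrac32\big(1-e^{-2(y-y_J)}\big)\leq3(y-y_J),\qquad\frac{d\zeta}{dy}=3-\tfrac35\sigma .
\]
Initially, $0<q<\zeta$. The inequality $q>0$ is preserved because $\Phi>0$ on $(y_J,0)$. At a point where $q=\zeta$, we have
\begin{equation}\label{cross}
\frac d{dt}(q-\zeta)=-\zeta\Big[\big(1-\tfrac2{49}\zeta^2\big)\big(6-\Phi/\zeta\big)-\big(3-\tfrac35\sigma\big)\Big].
\end{equation}
From the identity
\[
\tau^2+8\tau-2=\tfrac{63}4(\tau-1)\big(1-\tfrac\sigma{28}\big)+\tfrac7{16}\sigma^2
\]
and from $(3+\frac\sigma8)(1-\frac\sigma{28})\geq3$, we obtain
\[
\frac\Phi\zeta=\frac{140}3\cdot\frac{\tau-1}{\tau^2+8\tau-2}\leq\frac{80}{27}\Big(1-\frac\sigma{28}\Big)^{-1}<3+\frac\sigma8 .
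\]
Furthermore, $\frac2{49}\zeta^2\leq\frac\sigma{60}$. Thus the bracket in \eqref{cross} exceeds
\[
\big(1-\tfrac\sigma{60}\big)\big(3-\tfrac\sigma8\big)-3+\tfrac35\sigma\geq0 ,
\]
and $q<\zeta$ is preserved.

Since $q<3(y-y_J)$, the function $y$ does not reach $y_J$ in finite time. It decreases to a limit in $[y_J,0)$. The function $q$ is integrable and has bounded derivative, so $q\to0$. By \eqref{ode}, the limit of $y$ is then a zero of $\Phi$, and hence equals $y_J$.
\end{proof}

\end{document}
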